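\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fii}{\mathfrak{i}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\dist}{\operatorname{dist}}
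\newcommand{\sprod}[2]{\langle #1,#2\rangle}
\newcommand{\bs}{\backslash}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\title[Arithmetic quantum unique ergodicity at a single place]
{Arithmetic quantum unique ergodicity with Hecke operators at a single place}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove quantum unique ergodicity for joint quasimodes of the Laplacian and of the Hecke operators at one split place. The result holds on every irreducible congruence locally symmetric space, up to escape of mass in the non-compact case, with no condition on the spectral parameters. The main tool is a convexity argument on the affine building. It also shows that a representation of a split $p$-adic group induced from a proper reductive subgroup has no spherical discrete spectrum.
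\end{abstract}

\maketitle

\section*{Introduction}

Z.~Rudnick and P.~Sarnak \cite{RS} conjectured that on a compact negatively curved manifold the mass of Laplace eigenfunctions equidistributes as the eigenvalue grows. This is quantum unique ergodicity (QUE). Its arithmetic version (AQUE) concerns congruence locally symmetric spaces of any rank, and eigenfunctions of all the invariant differential operators and all the Hecke operators. It was proved for surfaces by E.~Lindenstrauss \cite{Lin} and K.~Soundararajan \cite{Sound}. L.~Silberman and A.~Venkatesh \cite{SV07,SV19} treated non-degenerate sequences on quotients coming from division algebras of prime degree, and Z.~Shem-Tov and L.~Silberman \cite{SS1} treated products of hyperbolic planes and $3$-spaces. In dimension $4$ a new obstacle appears: mass might concentrate along orbits of a subgroup that is too large for the usual amplifiers \cite{SS2}. A.~de Faveri and Z.~Shem-Tov \cite{dFS} recently excluded this for the Pitale lifts, and announced work with S.~Marshall on general forms in that dimension.

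A harder question is whether the Hecke operators at \emph{one} place are enough. Sh.~Brooks and E.~Lindenstrauss \cite{BL} showed that they are for compact surfaces, even for quasimodes. Z.~Shem-Tov \cite{ST} obtained the analogue for non-degenerate sequences on ${\rm SL}_n$ with $n$ prime. J.-Ph.~Anker, B.~R\'emy and B.~Trojan \cite{ART} constructed the required kernels on all affine buildings of reduced type and deduced positive entropy for $\RR$-split groups, with AQUE at a single place as their goal. The present paper reaches this goal for all groups.

Let $\bG$ be an absolutely almost simple, simply connected group over a number field $F$. Assume that $G=\bG(F\otimes_\QQ\RR)$ is not compact, and let $K$ be a maximal compact subgroup of $G$. Fix a finite place $v$ of degree one, so that $F_v=\QQ_p$, at which $\bG$ splits. Such places have positive density. Let $K_v$ be a hyperspecial subgroup of $G_v=\bG(F_v)$, and let $K^v$ be a compact open subgroup of the finite adelic points of $\bG$ away from $v$. Set
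\[
\Lambda=\bG(F)\cap K^v,\qquad \Gamma=\Lambda\cap K_v,\qquad X=\Gamma\bs G,\qquad M=\Gamma\bs G/K.
\]
The spherical Hecke algebra $\sA$ of $(G_v,K_v)$ acts on $L^2(M)$. Let $\Delta$ be the positive Laplacian of $M$.

\begin{maintheorem}\label{thA}
Let $(\varphi_j)$ be unit vectors in $L^2(M)$ and let $r_j\to\infty$. Assume that
\begin{enumerate}
\item[(i)] $\|(\Delta-r_j^2)\varphi_j\|=o(r_j)$;
\item[(ii)] for each $k\in\sA$ there are scalars $\chi_j(k)$ such that $\|k\varphi_j-\chi_j(k)\varphi_j\|\to0$.
\end{enumerate}
Then every weak-$\star$ limit of $|\varphi_j|^2{\rm dvol}_M$ is a constant multiple of ${\rm dvol}_M$. If $M$ is compact, these measures converge to the normalized volume. If $M$ has rank one, every semiclassical measure of $(\varphi_j)$ is a multiple of the Liouville measure.
\end{maintheorem}

Hecke--Maass forms satisfy (i) and (ii), but the theorem asks for much less. Only one place is used, the errors may tend to zero arbitrarily slowly, and no invariant differential operator other than $\Delta$ is involved. In particular no non-degeneracy condition is needed. We do not exclude escape of mass, and under these hypotheses it does occur. On the modular surface, the functions $y^{1/2+ir_j}$ cut off smoothly to $j\le\log y\le2j$ satisfy (i) and (ii) after normalization. We do not treat places at which $\bG$ is not split.

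Theorem \ref{thA} follows from a rigidity statement for \emph{Hecke measures}. These are defined in Section \ref{ss-hecke}; they include all weak-$\star$ limits of $|\varphi_j|^2dg$ with $\varphi_j\in L^2(X)$ unit vectors satisfying (ii).

\begin{maintheorem}\label{thB}
Let $Y\ne0$ be an element of the Lie algebra of $G$ such that ${\rm ad}\,Y$ is diagonalizable over $\RR$. Every Hecke measure on $X$ that is invariant under $\exp Y$ is a multiple of the Haar measure.
\end{maintheorem}

The obstacle of large subgroups is removed by a purely local result.

\begin{maintheorem}\label{thC}
Let $G_v$ be a split, almost simple, simply connected group over a $p$-adic field. Let $H$ be a proper connected reductive algebraic subgroup, and let $\sigma$ be any unitary representation of $H$. Then $\sA$ has no joint eigenvector among the $K_v$-fixed vectors of $\Ind_H^{G_v}\sigma$.
\end{maintheorem}

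For trivial $H$ this follows from Macdonald's Plancherel formula \cite{Mac}. For spherical subgroups and trivial $\sigma$, explicit spectral decompositions were obtained by Y.~Sakellaridis \cite{Sak}. Here $H$ and $\sigma$ are arbitrary, and neither needs to be tempered.

The proof of Theorem \ref{thB} has three steps.
\begin{itemize}
\item \textbf{Non-concentration.} We decompose a Hecke eigenfunction under the discrete geodesic flow of the building. Its leading component cannot point away from a convex set unless it carries mass to infinity. This gives Theorem \ref{thC}, and a uniform bound for the mass near rational subgroups of large height. The model is the use of convex functions in Rellich-type identities \cite{DG}. The induction on the dimension of the subgroup follows \cite{SS1}.
\item \textbf{Positive dimension.} Once those neighbourhoods are discarded, Hecke translates of a thin tube are disjoint. A Brooks--Lindenstrauss kernel then shows that exponentially many tubes are needed to carry the mass. This step follows \cite{BL,ST} and uses the decay estimate of \cite{ART}.
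\item \textbf{Invariance.} Hecke measures remain Hecke measures after conditioning on a Hecke-invariant function. We condition on the unstable leafwise measure, and positive dimension of the fibres forces invariance under a unipotent flow. Ratner's theorem concludes. This is in the spirit of D.~Rudolph \cite{Rud} and B.~Host \cite{Host}, and it replaces the low entropy method of \cite{Lin}.
\end{itemize}

Section \ref{s-build} contains the estimate on buildings, and Section \ref{s-disc} the proof of Theorem \ref{thC}. The first two steps above are carried out in Sections \ref{s-nonconc} and \ref{s-kernel}. Theorems \ref{thB} and \ref{thA} are proved in Section \ref{s-appl}. We write $f\lesssim g$ for $f\le Cg$. Constants may always depend on the groups and on the character $\chi$ fixed below.

\section{Affine buildings}\label{s-build}

In this section and the next, $G_v$ is as in Theorem \ref{thC}, and $q$ is the cardinality of the residue field. General references are \cite{BT} for buildings, \cite{BH} for ${\rm CAT}(0)$ geometry, and \cite{HKP,Mac} for Hecke algebras.

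\subsection{Chambers}
Let $\sX$ be the building of $G_v$, with its ${\rm CAT}(0)$ metric $d$. Let $o$ be the vertex fixed by $K_v$ and put $V=G_v\cdot o$. Each chamber $c$ has exactly one vertex $x(c)$ in $V$; we say that $c$ is \emph{based} at $x(c)$.

We identify the model apartment $\fa$ with its dual. We write $\Phi$ for the roots, $\Pi$ for the simple roots, $\rho$ for half the sum of the positive roots, $W$ for the Weyl group and $w_0$ for its longest element. Let $\fa_+$ be the closed positive chamber, $Q$ the coroot lattice, $Q_+=Q\cap\fa_+$, and $\tau^*=-w_0\tau$ for $\tau\in\fa$. Two chambers have a relative position $\pos(c,c')\in W\ltimes Q$.

Let $\lambda\in Q_+$. We call $c'$ a \emph{$\lambda$-successor} of $c$ if $\pos(c,c')$ is the translation $t_\lambda$. This means that some apartment can be identified with $\fa$ in such a way that $c$ is the fundamental alcove and $c'=c+\lambda$. Each chamber has $q^{2\sprod\rho\lambda}$ such successors. The same identification turns $\tau\in\fa_+$ into a tangent vector $\tau_c$ at $x(c)$. If $\pos(c,c')=w_0$, then $c$ and $c'$ are \emph{opposite}, and $\tau_c$ is antipodal to $\tau^*_{c'}$.

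\subsection{Hecke algebras}
The Iwahori--Hecke algebra $\sH$ acts on functions on chambers by
\[
T_wf(c)=\sum_{\pos(c,c')=w}f(c'),\qquad T_w^*=T_{w^{-1}}.
\]
The operators $\theta_\lambda=q^{-\sprod\rho\lambda}T_{t_\lambda}$, $\lambda\in Q_+$, extend to an embedding $f\mapsto f(\theta)$ of $\CC[Q]$ in $\sH$. If $f$ is invariant under a simple reflection $s$, then $f(\theta)$ commutes with $T_s$.

Functions on $V$ are regarded as functions of $x(c)$. Let $e\in\sH$ be the projection onto them. Then $\sH e$ is a free $\CC[Q]$-module with basis $e$. The centre $\CC[Q]^W$ of $\sH$ acts on functions on $V$ as the algebra $\sA$, and we identify the two. Macdonald's formula reads
\begin{equation}\label{mac}
ef(\theta)e=\frac1{W(q^{-1})}\sum_{w\in W}w(f\mathbf c)\,e,\qquad
\mathbf c(z)=\prod_{\alpha>0}\frac{1-q^{-1}z^{-\alpha^\vee}}{1-z^{-\alpha^\vee}}.
\end{equation}

A character $\chi$ of $\sA$ is evaluation at some $z\in{\rm Hom}(Q,\CC^\times)$, which is unique modulo $W$. The \emph{real part} of $z$ is the vector $\nu$ such that $|z^\lambda|=q^{\sprod\nu\lambda}$. From now on we fix a Hermitian character $\chi$, that is, one with $\bar z^{-1}\in Wz$. We choose $z$ with $\nu\in\fa_+$. Then $\nu^*=\nu$.

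Consider the finite-dimensional $\sH$-module
\[
\sM=\sH e/(\ker\chi)\sH e=\CC[Q]/(\ker\chi)\CC[Q]=\bigoplus_{\nu'\in W\nu}\sM_{\nu'},
\]
where $\sM_{\nu'}$ is the sum of the generalized eigenspaces of $\theta$ with real part $\nu'$. As $T_s$ commutes with $s$-invariant polynomials,
\begin{equation}\label{tri}
T_s^{\pm1}\sM_{\nu'}\subseteq\sM_{\nu'}+\sM_{s\nu'}.
\end{equation}
Let $P$ be the idempotent of the ring $\sM$ such that $\sM_\nu=\CC[Q]P$. We represent it by a polynomial invariant under the stabilizer $W_\nu$.

\begin{lemma}\label{lemP}
There is $\kappa\ne0$ such that, in $\sM$,
\[
T_sP=qP\quad\text{for simple }s\in W_\nu,\qquad eP=\kappa,\qquad eP(\theta)^*T_{w_0}P=q^{\ell(w_0)}\kappa.
\]
\end{lemma}

\begin{proof}
The first identity holds because $P(\theta)$ commutes with $T_s$. For the second, we may take $1-P$ vanishing to high order at the points of $Wz$ with real part $\nu$, and $P$ vanishing to high order at the others. Then only $W_\nu$ contributes to \eqref{mac}. The factors of $\mathbf c$ with $\sprod\nu{\alpha^\vee}=0$ symmetrize to $W_\nu(q^{-1})$, so
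\[
\kappa=\frac{W_\nu(q^{-1})}{W(q^{-1})}\prod_{\sprod\nu{\alpha^\vee}>0}\frac{1-q^{-1}z^{-\alpha^\vee}}{1-z^{-\alpha^\vee}}\ne0.
\]
For $\lambda\in Q_+$, lengths add in both products $t_{-\lambda}w_0=w_0t_{\lambda^*}$. Hence $\theta_\lambda^*T_{w_0}=T_{w_0}\theta_{\lambda^*}$. It follows that $f(\theta)^*T_{w_0}=T_{w_0}f^\dagger(\theta)$, where $f\mapsto f^\dagger$ is the antilinear ring automorphism induced by $\lambda\mapsto\lambda^*$. Since $\chi$ is Hermitian, it descends to $\sM$, and it maps $\sM_{\nu'}$ to $\sM_{\nu'^*}$. Thus $P^\dagger=P$ in $\sM$. The third identity follows from $P^2=P$ and $eT_{w_0}=q^{\ell(w_0)}e$.
\end{proof}

\subsection{Eigenfunctions outside a convex set}
Let $\psi$ be a $\chi$-eigenfunction on $V$ with values in a Hilbert space. For $a\in\sM$, the class of $he$, the function $\psi_a=h\psi$ on chambers is well defined. Fix a basis $(a_i)$ of $\sM$, and a norm $|\cdot|$ on $\sM$. If $R_0$ is a large enough constant, then
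\begin{equation}\label{defN}
\sN(x)^2:=\sum_{x(c)=x}\sum_i\|\psi_{a_i}(c)\|^2\lesssim\sum_{d(x,x')\le R_0}\|\psi(x')\|^2.
\end{equation}
We also take $R_0$ so large that each point of $\fa_+$ is within $R_0$ of $Q_+$.

Let $\sC\subseteq\sX$ be non-empty, closed and convex, and let $\pi$ be the nearest point projection onto $\sC$. For $x\in V\smallsetminus\sC$, let $n_x$ be the unit tangent vector at $x$ pointing to $\pi(x)$. The \emph{slope} of a chamber $c$ based at $x$ is
\[
{\rm sl}(c)=-|\nu|\cos\angle(n_x,\nu_c).
\]
It is an upper bound for the derivative of $d(\cdot,\sC)$ along $\nu_c$. Since $\nu^*=\nu$, the triangle inequality for angles gives
\begin{equation}\label{opp}
{\rm sl}(c)+{\rm sl}(c')\ge0\quad\text{if $c$ and $c'$ are opposite.}
\end{equation}
For $L\ge1$, the \emph{shadow} $\Sh_L(x)$ is the set of $x'\in V$ such that $d(x,x')\le L+R_0$ and the segment $[x',\pi(x')]$ passes within $R_0$ of $x$. For all $x'\in V$ and $R\ge1$,
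\begin{equation}\label{count}
\#\{x:\ 0<d(x,\sC)\le R,\ x'\in\Sh_L(x)\}\lesssim R,
\end{equation}
because these $x$ lie within $R_0$ of a segment of length at most $R+R_0$.

\begin{proposition}\label{key}
Let $c$ be based at $x\notin\sC$, with ${\rm sl}(c)\ge0$. Then for all $a\in\sM_\nu$ and $L\ge1$,
\[
\|\psi_a(c)\|^2\lesssim\frac{|a|^2}L\sum_{x'\in\Sh_L(x)}\sN(x')^2,
\]
with a constant independent of $\psi$, $\sC$, $c$ and $L$.
\end{proposition}

\begin{proof}
We first turn $c$ outwards. Choose a chamber $c^-$ based at $x$ and a unit vector $\omega\in\fa_+$ with $n_x=\omega^*_{c^-}$. Put $w=\pos(c^-,c)$ and $u=w^{-1}w_0$. Then ${\rm sl}(c)=-\sprod{\omega^*}{w\nu}=\sprod{u\omega}\nu$. With $b=T_u^{-1}a$ we have
\[
\psi_a(c)=\sum_{\pos(c,c^+)=u}\psi_b(c^+).
\]
Every $c^+$ in this sum is opposite to $c^-$, because $\ell(w)+\ell(u)=\ell(w_0)$. By \eqref{tri}, $b$ lies in the sum of the spaces $\sM_{y^{-1}\nu}$ with $y\le u$ in the Bruhat order. As $\nu$ and $\omega$ are dominant, these satisfy
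\begin{equation}\label{expo}
\sprod{y^{-1}\nu}\omega=\sprod\nu{y\omega}\ge\sprod\nu{u\omega}\ge0.
\end{equation}
It is enough to bound $\psi_b(c^+)$ for one such $c^+$.

By choosing logarithms, extend the action of $Q$ on $\sM$ to an action $\tau\mapsto\theta(\tau)$ of $\fa$. Put $f(t)=\psi_{\theta(t\omega)b}(c^+)$. By \eqref{expo}, $f$ solves an equation $\prod_{j=1}^n(\frac d{dt}-\beta_j)f=0$ with $n\le\dim\sM$ and ${\rm Re}\,\beta_j\ge0$. Consider the operators
\[
A_jf(t)=\frac nL\int_0^{L/n}e^{-\beta_js}f(t+s)\,ds.
\]
Each $1-A_j$ is an entire function of $\frac d{dt}$ that vanishes at $\beta_j$, so $\prod_j(1-A_j)f=0$. Each non-empty product of the $A_j$ has a kernel bounded by $n/L$ and supported in $[0,L]$. Expanding the product, we get
\begin{equation}\label{turan}
\|\psi_b(c^+)\|^2=\|f(0)\|^2\lesssim\frac1L\int_0^L\|f(t)\|^2dt.
\end{equation}

For each $t$ choose $\lambda\in Q_+$ with $|\lambda-t\omega|\le R_0$, and put $b_t=\theta(t\omega-\lambda)b$. Then $|b_t|\lesssim|a|$ and $f(t)=(\theta_\lambda\psi_{b_t})(c^+)$. By the Cauchy--Schwarz inequality,
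\[
\|f(t)\|^2\le\sum_{c'}\|\psi_{b_t}(c')\|^2,
\]
where $c'$ runs over the $\lambda$-successors of $c^+$.

In an apartment containing $c^+$ and $c'$, the vertex $x'=x(c')$ is within $R_0$ of the point $x_t=x+t\omega$. The vector $\omega_{c^+}$ is antipodal to $n_x$. Hence $x$ lies on the geodesic $[\pi(x),x_t]$, and $\pi(x_t)=\pi(x)$. The map $\pi$ is $1$-Lipschitz and the metric is convex, so $[x',\pi(x')]$ passes within $R_0$ of $x$. Thus $x'\in\Sh_L(x)$. A given $x'$ occurs only when $|t-d(x,x')|\le R_0$, so \eqref{turan} gives the result.
\end{proof}

\section{Absence of discrete spectrum}\label{s-disc}

\subsection{Convex cores}\label{ss-core}
Each point $x\in\sX$ defines a norm $\|\cdot\|_x$ on every rational representation of $G_v$, equivariantly in $x$. For a non-zero vector $\mathsf w$, the function $x\mapsto\log\|\mathsf w\|_x$ is a maximum of affine functions on each apartment. It is therefore convex.

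Suppose that $\mathsf w$ has a Zariski closed orbit and that its stabilizer has identity component $H$. Every connected reductive subgroup arises in this way, since $G_v/H$ is affine. Then $\log\|\mathsf w\|_x$ is $H$-invariant and proper modulo $H$. Let $\sC$ be a sublevel set, at a level above the minimum. It is closed, convex and $H$-cocompact; we call it a \emph{core} of $H$. On the $H$-cocompact set where $d(x,\sC)=1$, the function exceeds that level by a fixed amount. By convexity,
\begin{equation}\label{loj}
d(x,\sC)\lesssim1+\log^+\|\mathsf w\|_x.
\end{equation}

\subsection{A unitarity bound}
The next lemma is a case of the known ``fundamental parallelepiped'' bound; see \cite{Ciu,JLLM}. We recall the proof in the form that we need.

\begin{lemma}\label{fpp}
Let $H$ be split reductive. Suppose that a unitary representation of $H$ has an Iwahori-fixed joint eigenvector of the operators $\theta^H_\lambda$, whose eigenvalue has dominant real part $\eta$. Then $\sprod\eta{\beta^\vee}\le1$ for every simple root $\beta$ of $H$.
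\end{lemma}

\begin{proof}
Restrict to the affine Hecke algebra of the coroot lattice, and then induce to the extended algebra of the coweight lattice. This preserves unitarity and the real part on coroots, so we may assume that $H$ is adjoint. In this proof $\sH$ and $e$ refer to $H$. Let $\zeta$ be the eigenvalue and put $M(\zeta)=\sH\otimes_{\CC[\theta]}\CC_\zeta$.

When the real part of $\zeta$ is dominant, $M(\zeta)$ is generated by its spherical vector \cite{Kato}. It then has a unique irreducible quotient $L(\zeta)$, which is spherical and is the image of the long intertwining operator \cite{Cas,Kato}. Our eigenvector generates a unitary quotient of $M(\zeta)$. Hence $L(\zeta)$ is unitary.

Suppose that the set $\Pi'$ of simple roots with $\sprod\eta{\beta^\vee}>1$ is not empty. Let $\varpi$ be the sum of the corresponding fundamental weights, and put $\zeta_t=\zeta q^{t\varpi}$ for $t\ge0$. Any Weyl element sending $\eta$ to $-\eta$ sends $\varpi$ to $-\varpi$, so every $\zeta_t$ is Hermitian.

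The long intertwining operator is a product of rank one operators, indexed by the positive roots $\gamma$. Those for which $\gamma$ involves no root of $\Pi'$ can be placed first, and they do not depend on $t$. The others are invertible, because $|\zeta_t^{\gamma^\vee}|>q$. So $\dim L(\zeta_t)$ is constant. This dimension is the rank of the Hermitian form $(h,h')\mapsto\zeta_t(eh'^*he)$ on $\sH$, which is continuous in $t$ and non-negative at $t=0$. Hence every $L(\zeta_t)$ is unitary. But each $\theta^H_\lambda$ is uniformly bounded on unitary modules, while $\zeta_t$ is unbounded.
\end{proof}

\subsection{Proof of Theorem \ref{thC}}
Suppose that there is a non-zero eigenvector. It is a $\chi$-eigenfunction $\psi$ on $V$, for a Hermitian $\chi$, with $\psi(hx)=\sigma(h)\psi(x)$ and
\[
\sum_{x\in H\bs V}\frac{\|\psi(x)\|^2}{{\rm vol}(H_x)}<\infty.
\]
Let $\sS$ be the set of chambers $c$ such that $\psi_a(c)\ne0$ for some $a\in\sM_\nu$. It is not empty, since $e\psi_P=\kappa\psi$. As $\theta_\lambda$ is invertible on $\sM_\nu$, each chamber of $\sS$ has a $\lambda$-successor in $\sS$, for every $\lambda\in Q_+$. Let $\sC$ be any non-empty, closed, convex and $H$-cocompact subset of $\sX$.

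\smallskip\noindent
\emph{Step 1: a chamber of $\sS$ based outside $\sC$ has negative slope.}
Sum the inequality of Proposition \ref{key} over the $H$-orbits of vertices $x\notin\sC$ within distance $R$ of $\sC$, with weights ${\rm vol}(H_x)^{-1}$. Since $H$ is unimodular, we may exchange the roles of $x$ and $x'$. By \eqref{defN} and \eqref{count}, the total is $O(R/L)$. Letting $L\to\infty$ proves the claim.

\smallskip\noindent
\emph{Step 2: let $c\in\sS$ and $D>0$. If $t$ is large and $\lambda\in Q_+$ satisfies $|\lambda-t\nu|\le D$, then every $\lambda$-successor $c'\in\sS$ of $c$ is based in $\sC$.}
Suppose that $x'=x(c')\notin\sC$, and work in an apartment containing $c$ and $c'$. The point $x'-t\nu$ is within $D$ of $x(c)$. By Step 1 and the convexity of $d(\cdot,\sC)$,
\[
d(x',\sC)+t\,|{\rm sl}(c')|\le d(x'-t\nu,\sC)\le D+d(x(c),\sC).
\]
Within a bounded distance of $\sC$ there are finitely many $H$-orbits of chambers, and so finitely many negative slopes. Thus $t$ is bounded.

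\smallskip\noindent
\emph{Step 3: $H$ contains a maximal split torus of $G_v$.}
Take for $\sC$ a core of $H$, and fix $c\in\sS$. Let $\fa_H\subseteq\fa$ correspond to a maximal split torus of $H$. By the Cartan decomposition of $H$, the vectorial distances from $x(c)$ to the points of $\sC$ stay within some distance $D_0$ of $W\fa_H$. Step 2 now shows that, for every $\tau\in\fa_+$ and all large $t$, the point $\tau+t\nu$ is within $D_0+R_0$ of $W\fa_H$. If $\fa_H\ne\fa$, this fails when $\tau$ is far from $W\fa_H$. Indeed, the ray moves away from the subspaces that do not contain $\nu$, and keeps its distance from the others.

\smallskip\noindent
\emph{Step 4: the exponent of $\sigma$.}
Let $T\subseteq H$ be such a torus and let $\mathsf A$ be its apartment. We now take $\sC=H\mathsf A$. By the Bruhat decomposition of $H$, any two chambers of $\sC$ lie in a common apartment $h\mathsf A$. So $\sC$ is convex, and Steps 1 and 2 apply to it.

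Let $c\in\sS$ be based in $\sC$. Let $c'\in\sS$ be equal to $c$ or to a successor of $c$. We claim that $c'\subseteq\sC$. By Step 2, $c'$ has a $\lambda$-successor based at some $x''\in\sC$, with $\lambda$ regular. Then $c'$ lies in the parallelepiped $(x(c)+\fa_+)\cap(x''-\fa_+)$. This parallelepiped is contained in every apartment through $x(c)$ and $x''$, which proves the claim.

By Step 2 such a chamber $c$ exists. After translating by $H$ we may assume that $c\subseteq\mathsf A$. Identify $\mathsf A$ with $\fa$ so that $c$ is the fundamental alcove. This orders the root system $\Phi_H\subsetneq\Phi$ of $H$, and defines $\Pi_H$ and $\rho_H$. Let $I_H$ be the Iwahori subgroup of $H$ that fixes $c$. Every chamber of $\sC$ is $I_H$-conjugate to a chamber of $\mathsf A$. Hence the $\lambda$-successors of $c$ that lie in $\sC$ form the $I_H$-orbit of $c+\lambda$, which has $q^{2\sprod{\rho_H}\lambda}$ elements. The other successors are not in $\sS$. Therefore
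\begin{equation}\label{inter}
\theta_\lambda^H\psi_a(c)=q^{\sprod{\rho-\rho_H}\lambda}\,\psi_{\theta_\lambda a}(c)\qquad(a\in\sM_\nu),
\end{equation}
first for $\lambda\in Q_+$ and then for all $\lambda\in Q$. So $\sigma$ has an $I_H$-fixed eigenvector of the $\theta_\lambda^H$ whose eigenvalue has real part
\[
\eta=\nu+\rho-\rho_H.
\]
For $\beta\in\Pi_H$ we have $\sprod\eta{\beta^\vee}=\sprod\nu{\beta^\vee}+\sprod\rho{\beta^\vee}-1\ge0$. Thus $\eta$ is dominant for $H$.

\smallskip\noindent
\emph{Step 5: conclusion.}
As $\sM_\nu=\CC[Q]P$, equation \eqref{inter} shows that $\psi_P(c)\ne0$. Let $\alpha\in\Pi$ be orthogonal to $\nu$. By Lemma \ref{lemP}, $\psi_P$ is constant on the $q+1\ge3$ chambers through the $\alpha$-panel of $c$. They all belong to $\sS$, and hence lie in $\sC$. So $I_H$ moves the chamber $s_\alpha c$, which forces $\alpha\in\Phi_H$.

Suppose that some $\beta\in\Pi_H$ is not in $\Pi$. If $\beta$ were orthogonal to $\nu$, it would be a sum of several simple roots orthogonal to $\nu$. These lie in $\Phi_H$, which contradicts $\beta\in\Pi_H$. So $\sprod\nu{\beta^\vee}>0$. Also $\sprod\rho{\beta^\vee}\ge2$. Hence $\sprod\eta{\beta^\vee}>1$, contrary to Lemma \ref{fpp}.

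It follows that $\Pi_H\subsetneq\Pi$. Choose a non-zero $\lambda\in Q_+$ orthogonal to $\Pi_H$. Then $\theta^H_\lambda$ is the action of a central element of $H$, so it is unitary. But $\sprod\eta\lambda\ge\sprod\rho\lambda>0$. This contradiction proves Theorem \ref{thC}.\qed

\begin{corollary}\label{dini}
Let $H_1,\dots,H_m$ be proper connected reductive subgroups with cores $\sC_i$, and let $\varepsilon>0$. There is a self-adjoint $k\in\sA$ with $\chi(k)=1$ and the following property. For each $i$ and each unitary representation $\sigma$ of $H_i$, we have $\|k\xi\|\le\varepsilon\|\xi\|$ for every $K_v$-fixed $\xi\in\Ind_{H_i}^{G_v}\sigma$ supported within $R_0$ of $\sC_i$.
\end{corollary}

\begin{proof}
Such a $\xi$ is determined by its values at finitely many vertices $x_1,\dots,x_n$. The state $k\mapsto\sprod{k\xi}\xi$ depends continuously on the matrix function $h\mapsto\sprod{\sigma(h)\xi(x_a)}{\xi(x_b)}$. For unit vectors $\xi$, these positive definite functions are uniformly bounded and bi-invariant under fixed compact open subgroups. They form a compact set for pointwise convergence, by the GNS construction. So the states form a compact set.

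Let $k_1,\dots,k_l$ generate $\sA$, and put $D=\sum_j(k_j-\chi(k_j))^*(k_j-\chi(k_j))$. Let $B$ exceed the norm of $D$ in all unitary representations. By Theorem \ref{thC} and the spectral theorem, $\|(1-D/B)^n\xi\|$ decreases to $0$. By Dini's theorem the convergence is uniform. Take $k=(1-D/B)^n$ with $n$ large.
\end{proof}

\section{Non-concentration near rational subgroups}\label{s-nonconc}

\subsection{Hecke measures}\label{ss-hecke}
We return to the setting of the introduction. By strong approximation $\Lambda$ is dense in $G_v$, so $X=\Lambda\bs(G\times V)$. We write $y=(g,x)$ both for a point of $G\times V$ and for its image in $X$. The \emph{Hecke distance} between two points of $X$ is the least value of $d(x,x')$ over lifts $(g,x)$ and $(g,x')$ with the same $g$.

A measure $\mu$ on $X$ with $\mu(X)\le1$ is a \emph{Hecke measure}, with eigenvalue $\chi$, if its lift to $G$ is the term $\mu_{o,o}$ of a family $(\mu_{x,x'})_{x,x'\in V}$ of complex Radon measures on $G$ such that
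\begin{enumerate}
\item[(a)] the matrix $(\mu_{x,x'}(f))$ is positive semi-definite for every non-negative $f\in C_c(G)$;
\item[(b)] $\gamma_*\mu_{x,x'}=\mu_{\gamma x,\gamma x'}$ for all $\gamma\in\Lambda$;
\item[(c)] $x\mapsto\mu_{x,x'}$ is a $\chi$-eigenfunction for every $x'$.
\end{enumerate}
The basic example is $\mu_{x,x'}=\lim_j\varphi_j(g,x)\overline{\varphi_j(g,x')}\,dg$.

Choose a $\Lambda$-quasi-invariant measure $m$ that dominates all the $\mu_{x,x'}$. For almost every $g$, their densities form the Gram matrix of a $\chi$-eigenfunction $\psi(g,\cdot)$ with values in a Hilbert space $\mathscr K_g$, which we take to be spanned by these values. By (b), $\Lambda$ acts on the field $(\mathscr K_g)$ in such a way that the half-density $\psi\,dm^{1/2}$ is invariant. The $\Lambda$-invariant half-densities on $G\times G_v$ that are square-integrable modulo $\Lambda$ form a unitary representation $\sL$ of $G_v$. Bounded Borel functions on $X$ act on $\sL$ by multiplication. The vector $\psi\in\sL$ is a $\chi$-eigenvector, and $\|1_E\psi\|^2=\mu(E)$. In particular $\chi$ is Hermitian if $\mu\ne0$. Integrals over $X$ of quadratic expressions in $\psi$ are understood with respect to $m$.

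A Borel map $\Theta$ on $X$ is \emph{Hecke-invariant} if, on some conull set, it takes equal values at points at finite Hecke distance. It then lifts to a $\Lambda$-invariant map on a subset of $G$ that carries all the $\mu_{x,x'}$. Disintegrating the $\mu_{x,x'}$ over $\Theta$ preserves (a), (b) and (c). Hence:
\begin{equation}\label{cond}
\text{\emph{almost every conditional measure of $\mu$ on a fibre of $\Theta$ is a Hecke measure with eigenvalue $\chi$.}}
\end{equation}

\subsection{Heights}\label{ss-heights}
Let $\fg_F$ be the Lie algebra of $\bG$, so that $\fg=\fg_F\otimes_\QQ\RR$ is that of $G$. Fix a lattice in $\fg_F$, over the integers of $F$, that is stable under $K^vK_v$. For $x=g_vo$, let $L_x$ be the lattice obtained by applying $\Ad(g_v)$ to its completion at $v$.

Let $\bS$ be a connected $F$-subgroup with Lie algebra $\fs$, and let $y=(g,x)$. We write $\fs_y=\Ad(g)^{-1}(\fs\otimes_\QQ\RR)$. The \emph{height} $\hgt_y(\bS)$ is the covolume of $\Ad(g)^{-1}(L_x\cap\fs)$ in $\fs_y$. Both are unchanged when $\Lambda$ acts on $y$ and $\bS$ together. Moving $x$ by a distance $r$ changes the height by a factor $e^{O(r)}$.

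Suppose that $y$ lies in a fixed compact set $\Omega\subseteq X$, and that $N\ge1$. Cramer's rule gives the following bounds, with constants depending on $\Omega$. If $\fs$ and $\fs'$ have height at most $e^N$, then $\fs\cap\fs'$, the normalizer of $\fs$, and the radical of the Killing form on $\fs$ have height $e^{O(N)}$. Moreover
\begin{equation}\label{cramer}
\dist(Y,(\fs\cap\fs')_y)\le e^{O(N)}\bigl(\dist(Y,\fs_y)+\dist(Y,\fs'_y)\bigr)\qquad(Y\in\fg).
\end{equation}

\subsection{The main estimate}
All constants below are uniform over the Hecke measures $\mu$ with eigenvalue $\chi$.

\begin{proposition}\label{coherent}
Let $\Omega\subseteq X$ be compact and let $\varepsilon>0$. There is $A\ge1$ with the following property. Let $N\ge A$, and let $E\subseteq\Omega$ be a Borel set. Suppose that to each $y\in G\times V$ above $E$ there is attached a non-trivial proper connected $F$-subgroup $\bS(y)$, in a Borel and $\Lambda$-equivariant way. Suppose also that
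\[
\hgt_y(\bS(y))\le e^N,\qquad\text{and}\qquad\bS(g,x)=\bS(g,x')\ \text{ whenever both are defined and }d(x,x')\le AN.
\]
Then $\mu(E)\le\varepsilon$.
\end{proposition}

\begin{proof}
Let $R\ge1$ be a parameter, to be chosen in terms of $\varepsilon$.

\smallskip\noindent
\emph{Step 1: convex sets.}
Suppose first that $\bS=\bS(y)$ is reductive, and let $\bH$ be the identity component of its normalizer. Then $\bH$ is proper, reductive, and of finite index in its own normalizer. Its connected centre is a maximal torus in the centralizer of its derived group. Hence such subgroups fall into finitely many conjugacy classes over $\bar F_v$, and so, by finiteness of Galois cohomology, into finitely many $G_v$-conjugacy classes.

Let $e_\fh\in{\rm End}(\fg_F)$ be the Killing-orthogonal projection onto the Lie algebra of $\bH$. Its stabilizer is the normalizer of $\bH$, so its orbit is closed by Luna's criterion \cite{Luna}. Put $\sC(y)=\{x'\in\sX:\|e_\fh\|_{x'}\le t_0\}$, where $t_0$ is so large that this is a core for every class. Since $\bH$ has height $e^{O(N)}$, we have $\|e_\fh\|_x\le e^{O(N)}$. By \eqref{loj}, $d(x,\sC(y))=O(N)$.

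Suppose next that $\bS$ is not reductive. Replacing a group repeatedly by the normalizer of its unipotent radical leads, in boundedly many steps, to a proper parabolic $F$-subgroup \cite{BoT}. Its unipotent radical $\mathbf N$ has height $e^{O(N)}$ at $y$. Let $\mathsf w$ span the top exterior power of the Lie algebra of $\mathbf N$. Up to an additive constant, $\log\hgt_{(g,x')}(\mathbf N)$ equals $\log\|\mathsf w\|_{x'}$. So it extends to $\sX$ as a positive multiple of a Busemann function, with finitely many possible multiples. Heights are bounded below on $\Omega$. We can therefore fix a level, depending only on $\Omega$ and $R$, whose sublevel set $\sC(y)$ satisfies $R+2R_0<d(x,\sC(y))=O(N)$.

In both cases $\sC(y)$ is a $\Lambda$-equivariant function of $g$ and $\bS(y)$. Let $E^r$ be the $r$-neighbourhood of $E$ for the Hecke distance. Put $L=A'N$, where $A'$ is chosen below. If $A$ is large in terms of $A'$ and $R$, then $\bS(y)$ and $\sC(y)$ extend to $E^{R+R_0}$. The extensions agree at any two points $(g,x)$ and $(g,x')$ with $d(x,x')\le2L+2R_0$. On $E^R$ we have $d(x,\sC(y))\le DN$, where $D$ depends only on $\Omega$ and $R$. Put
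\[
E_0=\{y\in E^{R+R_0}:d(x,\sC(y))\le R_0\}.
\]
Only the reductive case contributes to $E_0$.

\smallskip\noindent
\emph{Step 2: pairing opposite chambers.}
Let $\varpi(y)=\max\bigl(0,1-\dist(y,E)/R\bigr)$, for the Hecke distance. On Iwahori-fixed vectors of $\sL$, its commutator with any fixed element of $\sH$ has norm $O(1/R)$. By Lemma \ref{lemP},
\[
\sprod{\varpi T_{w_0}\psi_P}{\psi_P}=\sprod{\varpi\,eP(\theta)^*T_{w_0}\psi_P}\psi+O(1/R)=\kappa'\int\varpi\,d\mu+O(1/R),
\]
where $\kappa'\ne0$ depends only on $\chi$. The left side equals
\[
\int_X\varpi(y)\sum_{c,c'}\sprod{\psi_P(g,c')}{\psi_P(g,c)},
\]
where $(c,c')$ runs over the pairs of opposite chambers based at $x$.

By \eqref{defN}, the points with $x\in\sC(y)$ contribute $O(\mu(E_0))$. At any other point, \eqref{opp} shows that $c$ or $c'$ has non-negative slope. By Proposition \ref{key}, the inner sum is then at most a constant times $\sN(y)B(y)$, where
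\[
B(y)^2=\frac1L\sum_{x'\in\Sh_L(x)}\sN(g,x')^2.
\]
We have $\int_X\sN^2\lesssim1$. We integrate $B^2$ over these points of $E^R$, and exchange the roles of $x$ and $x'$, as $\Lambda$-invariance allows. For given $(g,x')$, the vertices $x$ that occur are within $2L+2R_0$ of each other, so they share the same convex set. By \eqref{count} there are $O(DN)$ of them. Hence $\int B^2\lesssim DN/L$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{main}
\mu(E)\le\int\varpi\,d\mu\lesssim\frac1R+\mu(E_0)+\Bigl(\frac D{A'}\Bigr)^{1/2}.
\end{equation}
The implied constant does not depend on $R$, $A'$ or $\Omega$.

\smallskip\noindent
\emph{Step 3: the cores.}
Let $\varepsilon'>0$, and let $k$ be given by Corollary \ref{dini} for $\varepsilon'$ and the finitely many classes of Step 1. We take $A'$ larger than the radius of the support of $k$. Put $\xi=1_{E_0}\psi$. Then $\|k\xi\|^2=\sprod{k^2\xi}\xi$ involves only pairs of points that have the same group $\bH$.

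For each $\bH$, let $\xi_\bH$ be the restriction of the lift of $\xi$ to the points whose group is $\bH$. It is invariant under $\Lambda_\bH=\Lambda\cap\bH(F)$, which has some finite index $i_\bH$ in the stabilizer of $\bH$ in $\Lambda$. Taking norms modulo $\Lambda_\bH$, and summing over $\Lambda$-conjugacy classes, we get
\[
\|k\xi\|^2=\sum_\bH i_\bH^{-1}\|k\xi_\bH\|^2,\qquad\|\xi\|^2=\sum_\bH i_\bH^{-1}\|\xi_\bH\|^2.
\]
The square-integrable $\Lambda_\bH$-invariant half-densities on $G\times G_v$ form the representation induced from those on $G\times\bH(F_v)$. In it, $\xi_\bH$ is supported within $R_0$ of the core. So $\|k\xi\|\le\varepsilon'\|\xi\|$, and
\[
\mu(E_0)=\sprod\xi\psi=\sprod{k\xi}\psi\le\varepsilon'.
\]
To conclude from \eqref{main}, choose $R$ and $\varepsilon'$, then $A'$, and finally $A$.
\end{proof}

\subsection{Diophantine consequences}
Fix a non-zero $Y\in\fg$ and a compact set $\Omega\subseteq X$. Let $\Omega(N,\delta)$ be the set of $y\in\Omega$ for which there is a proper connected $F$-subgroup $\bS$ with
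\[
\hgt_y(\bS)\le e^N\qquad\text{and}\qquad\dist(Y,\fs_y)\le\delta.
\]

\begin{proposition}\label{dioph}
For every $\varepsilon>0$ there is $A$ such that $\mu(\Omega(N,e^{-AN}))\le\varepsilon$ for all $N\ge A$.
\end{proposition}

\begin{proof}
Define $\Omega_n(N,\delta)$ in the same way, with the condition $\dim\bS\le n$. We prove the statement for $\Omega_n$ by induction on $n$. For $n=0$ the set is empty once $\delta<|Y|$.

Let $A_1$ be the constant for $n-1$ and $\varepsilon/2$. Let $A_2$ be given by Proposition \ref{coherent} for $\varepsilon/2$. For a large constant $C$, put $N'=CA_2N$ and $\delta=e^{-(A_1+1)N'}$. Consider
\[
E=\Omega_n(N,\delta)\smallsetminus\Omega_{n-1}(N',e^{-A_1N'}).
\]
For $y\in E$, any subgroup $\bS(y)$ showing that $y\in\Omega_n(N,\delta)$ has dimension exactly $n$.

Suppose that $(g,x)$ and $(g,x')$ lie above $E$, with $d(x,x')\le A_2N$; we allow $x=x'$. Any two subgroups attached to them have height $e^{O(A_2N)}$ at $(g,x)$, and their Lie algebras are within $\delta$ of $Y$. If they were distinct, \eqref{cramer} applied to their intersection would put $(g,x)$ in $\Omega_{n-1}(N',e^{-A_1N'})$. So they coincide. Thus $\bS(y)$ is well defined and satisfies the hypotheses of Proposition \ref{coherent}. Hence $\mu(E)\le\varepsilon/2$, and $\mu(\Omega_n(N,\delta))\le\varepsilon$.
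\end{proof}

\begin{corollary}\label{null}
Let $Y\in\fg$ be non-zero. For $\mu$-almost every $\Gamma g$, the vector $\Ad(g)Y$ does not lie in the real Lie algebra of any proper $\QQ$-subgroup of ${\rm Res}_{F/\QQ}\bG$.
\end{corollary}

\begin{proof}
Let $\fs(g)\subseteq\fg_F$ be the smallest Lie algebra of a $\QQ$-subgroup whose real span contains $\Ad(g)Y$. It is $\Lambda$-equivariant and takes countably many values. Fix a value $\fs\ne\fg_F$, and let $O=\{g:\fs(g)=\fs\}$. The span $F\fs$ is the Lie algebra of an $F$-subgroup. If it is proper, $O$ is null by Proposition \ref{dioph}.

Suppose that $F\fs=\fg_F$. Let $\mathbf N$ be the normalizer of $\fs$ in ${\rm Res}_{F/\QQ}\bG$. Its Lie algebra $\fn$ is proper and contains $\fs$. Since $F_v=\QQ_p$, the algebra $\fn\otimes\QQ_p$ projects onto $\fg_v=\fg_F\otimes_FF_v$. So its intersection with $\fg_v$ is an ideal of $\fg_v$. If this ideal were $\fg_v$, Galois conjugation would give $\fn=\fg_F$. Hence it is zero.

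The projection of $\mathbf N(\QQ_p)$ to the other factors above $p$ therefore has finite kernel, and is a proper map. It follows that the stabilizer $\Lambda\cap\mathbf N(\QQ)$ of $O$ has compact closure $J$ in $G_v$. The restriction of $\psi$ to $O\times G_v$ is then a square-integrable eigenvector in a representation induced from $J$. Such a representation embeds in a multiple of $L^2(G_v)$. By Theorem \ref{thC} for the trivial subgroup, the restriction vanishes. So $O$ is null.
\end{proof}

\section{Kernel construction and positive dimension}\label{s-kernel}

For $\lambda\in Q_+$, let $m_\lambda\in\sA$ be the sum of the monomials in the orbit $W\lambda$. We use the following result of Anker, R\'emy and Trojan \cite[Theorem 2.3]{ART}. The kernel $m_\lambda(x,x')$ vanishes for $d(x,x')>|\lambda|$, and there is $c>0$ such that
\begin{equation}\label{decay}
\sup_{x,x'}|m_\lambda(x,x')|\lesssim e^{-c|\lambda|}.
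\end{equation}
The next lemma is a variant of their construction, and of those in \cite{BL,ST}, for a fixed eigenvalue.

\begin{lemma}\label{kernel}
There is $c>0$ such that, for infinitely many integers $n$, there is a self-adjoint $k_n\in\sA$ with the following properties:
\begin{enumerate}
\item[(i)] $k_n(x,x')$ vanishes unless $d(x,x')\lesssim n$;
\item[(ii)] $\sup|k_n(x,x')|\lesssim e^{-cn}$;
\item[(iii)] $k_n\ge-1$ in every unitary representation, and $\chi(k_n)\ge7$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varrho$ be the sum of the positive coroots. Put
\[
S=\sum_{j=1}^{16}m_{jn\varrho},\qquad k_n=\frac{S^2}{16|W|}-1.
\]
As $\varrho$ is regular and $\varrho^*=\varrho$, the element $S$ is self-adjoint and $S^2$ has constant term $16|W|$. So $k_n$ is a combination of the $m_{n\lambda}$, where the $\lambda\ne0$ and the coefficients do not depend on $n$. This gives (i), (ii) and $k_n\ge-1$.

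Write $z=q^\nu s$ with $s$ unitary. For infinitely many $n$, the point $s^n$ is so close to $1$ that ${\rm Re}\,s^{jnw\varrho}\ge\frac12$ for all $j\le16$ and $w\in W$. By the inequality of arithmetic and geometric means, $\sum_wq^{jn\sprod\nu{w\varrho}}\ge|W|$. Hence $\chi(S)\ge8|W|$, and $\chi(k_n)\ge4|W|-1\ge7$.
\end{proof}

Give $G$ a left-invariant Riemannian metric, and write $|h|$ for the distance from $h$ to $1$. Fix a non-zero $Y\in\fg$. An \emph{$N$-tube} is a subset of $X$ of the form
\[
\{yh:\ |h|\le1,\ |\Ad(h)Y-Y|\le e^{-N}\}.
\]

\begin{proposition}\label{dim}
Let $\Omega\subseteq X$ be compact. There are $c>0$ and infinitely many $N$ with the following property. If $\mu$ is a Hecke probability measure with eigenvalue $\chi$, and $E\subseteq\Omega$ satisfies $\mu(E)\ge\frac34$, then at least $e^{cN}$ $N$-tubes are needed to cover $E$.
\end{proposition}

\begin{proof}
Let $n$ be a large integer as in Lemma \ref{kernel}, and let $A$ be given by Proposition \ref{dioph} for $\varepsilon=\frac14$. For a large constant $C$, put $N=\lceil(A+1)Cn\rceil$. Removing $\Omega(Cn,e^{-ACn})$ from $E$, we keep $\mu(E)\ge\frac12$. Let $\xi=1_E\psi$. The operator $k_n+1$ is non-negative and has the unit vector $\psi$ as an eigenvector. Hence
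\[
\sprod{k_n\xi}\xi\ge8|\sprod\xi\psi|^2-\|\xi\|^2\ge8\mu(E)^2-1\ge1.
\]

Suppose that $(g,x_1)$ and $(g,x_2)$ lie above $E$ and above the same $N$-tube, with $x_1\ne x_2$ and $d(x_1,x_2)\lesssim n$. Then there are $\gamma\in\Lambda$ and $h\in G$ such that
\[
\gamma x_2=x_1,\qquad\gamma=ghg^{-1},\qquad|h|\le2,\qquad|\Ad(h)Y-Y|\lesssim e^{-N}.
\]
The element $\gamma$ is not central, since it moves a vertex. In a reduced basis of $\Ad(g)^{-1}L_{x_1}$, the map $\Ad(h)$ is a bounded rational matrix with denominator $e^{O(n)}$. By Cramer's rule, its fixed space has height $e^{O(n)}$ and is within $e^{O(n)-N}$ of $Y$. This space corresponds to the Lie algebra of the centralizer of $\gamma$. If $C$ is large, it follows that $(g,x_1)\in\Omega(Cn,e^{-ACn})$, which we have excluded.

So if $E$ is covered by $l$ tubes, each $(g,x)$ has at most $l$ neighbours $(g,x')$ above $E$ with $k_n(x,x')\ne0$. Schur's test gives $1\le\sprod{k_n\xi}\xi\lesssim le^{-cn}$. Since $N=O(n)$, the proposition follows.
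\end{proof}

\section{Applications}\label{s-appl}

\subsection{Leafwise measures}
Let $Y$ be as in Theorem \ref{thB}, put $a=\exp Y$, and let
\[
U=\{u\in G:\ a^nua^{-n}\to1\text{ as }n\to+\infty\}.
\]
Let $\mu$ be a finite $a$-invariant measure on $X$. We use the standard theory of its leafwise measures $\mu_y^U$ \cite[\S\S6--7]{EL}. These are Radon measures on $U$, defined up to scalars, and we normalize them on the unit ball. The following facts hold on a conull $a$-invariant set $X'$.
\begin{enumerate}
\item[(L1)] Up to scalars, $\mu_{ya}^U$ is the image of $\mu_y^U$ under $u\mapsto a^{-1}ua$. If $y,yu\in X'$, then $\mu_{yu}^U$ is its image under left translation by $u^{-1}$.
\item[(L2)] Leafwise measures do not change if $\mu$ is multiplied by, or conditioned on, a function that is constant along $U$-orbits.
\item[(L3)] If almost every $\mu^U_y$ is right-invariant under a connected subgroup of $U$, then $\mu$ is invariant under that subgroup.
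\item[(L4)] (Hopf's argument.) An $a$-invariant measurable function is constant along $U$-orbits, after removal of a null set.
\end{enumerate}
Put $\Theta(y)=\mu_y^U$. The next observation is a form of the product lemma of \cite{Lin}.

\begin{lemma}\label{product}
The map $\Theta$ is Hecke-invariant.
\end{lemma}

\begin{proof}
Let $\tilde\mu$ be the lift of $\mu$ to $G$, and let $\gamma\in\Lambda$. Both $\tilde\mu$ and $\gamma_*\tilde\mu$ descend to finite $a$-invariant measures on $(\Gamma\cap\gamma\Gamma\gamma^{-1})\bs G$. Their densities with respect to their sum are $a$-invariant. By (L4) and (L2), each of the two measures has the same leafwise measures as the sum. The leafwise measure of $\gamma_*\tilde\mu$ at $\gamma g$ is $\Theta(g)$. So $\Theta(\gamma g)=\Theta(g)$ whenever $g$ and $\gamma g$ lie in a suitable $\tilde\mu$-conull set. As $\Lambda$ is countable, the lemma follows.
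\end{proof}

\subsection{Proof of Theorem \ref{thB}}
Let $\mu$ be an $a$-invariant Hecke probability measure. Let $I_y$ be the closed subgroup of those $u\in U$ whose left translation preserves $\mu_y^U$ up to a scalar.

\smallskip\noindent
\emph{Step 1: $I_y$ is non-trivial almost everywhere.}
The set where $I_y$ is trivial is invariant under $a$ and $U$, and it is Hecke-invariant. Suppose that it has positive measure. By \eqref{cond} and (L2), we may restrict to it and assume that it is conull. By (L1),
\begin{equation}\label{inj}
y,yu\in X',\quad u\in U,\quad\Theta(y)=\Theta(yu)\quad\Longrightarrow\quad u=1.
\end{equation}
We will deduce that some fibre of $\Theta$ is mostly covered by few tubes.

Fix a compact set $\Omega$ with $\mu(\Omega)\ge0.9$. Choose $C_1>1$ such that $|a^{\mp1}ha^{\pm1}|\le C_1|h|$ for all $h$. Choose $r\in(0,1)$ so small that the ball of radius $C_1r$ lies in an exponential chart. Let $D$ be such that every subset of $G$ of diameter at most $C_1r$ splits into $D$ sets of diameter at most $r$.

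Let $\epsilon\in(0,0.01)$. By Lusin's theorem there is a compact set $Z\subseteq X'$ on which $\Theta$ is continuous, with $\mu(Z)\ge1-\epsilon^2$. By \eqref{inj} and compactness, there is $\delta>0$ such that
\begin{equation}\label{sep}
y,yh\in Z,\quad r\le|h|\le C_1r,\quad\dist(h,U)\le\delta\quad\Longrightarrow\quad\Theta(y)\ne\Theta(yh).
\end{equation}

For an integer $T$, let $E_T$ be the set of $y\in\Omega\cap X'$ such that $ya^{-T}\in Z$ and the set
\[
B(y)=\{n:\ |n|\le T,\ ya^n\notin Z\}
\]
has at most $\epsilon(2T+1)$ elements. By Markov's inequality, $\mu(E_T)\ge0.9-\epsilon^2-\epsilon\ge\frac34$. By \eqref{cond} and Lemma \ref{product}, some fibre of $\Theta$ carries a Hecke probability measure that gives $E_T$ mass at least $\frac34$. Let $E$ be the part of $E_T$ in this fibre.

Cover $Z$ by finitely many balls of a small radius $\delta'$, independent of $T$. Divide $E$ into classes according to the set $B(y)$ and a ball containing $ya^{-T}$. Fix one class, with $B(y)=B$. Lift its points to $G$ so that at time $-T$ they lie in a single ball of radius $\delta'$. For two lifted points $g$ and $g'$, let $h_n=(ga^n)^{-1}g'a^n$. We can write $h_{-T}=ub$, where $u\in U$ and $b$ is an element of size $O(\delta')$ in the subgroup that is not expanded by $h\mapsto a^{-1}ha$. Hence $\dist(h_n,U)\le\delta$ for all $n\ge-T$, provided that $\delta'$ is small.

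Call a subset of the class an \emph{$n$-cluster} if $|h_i|\le r$ for all its pairs and all $-T\le i\le n$. The whole class is a $(-T)$-cluster. An $(n-1)$-cluster has diameter at most $C_1r$ at time $n$, so it splits into $D$ many $n$-clusters. If $n\notin B$, it is already an $n$-cluster. Indeed, at time $n$ its points lie in $Z$, and by (L1) they have the same value of $\Theta$, so \eqref{sep} applies. Thus the class splits into at most $D^{|B|}$ many $T$-clusters.

In a $T$-cluster, the components of $\log h_0$ outside the centralizer of $Y$ are $O(e^{-c_0T})$, where $c_0>0$ depends only on $Y$. Hence each $T$-cluster lies in an $N$-tube if $T=\lceil2N/c_0\rceil$ and $N$ is large. So the number of $N$-tubes needed to cover $E$ is at most
\[
O_\epsilon(1)\sum_{j\le\epsilon(2T+1)}\binom{2T+1}jD^j\le O_\epsilon(1)\,e^{\beta(\epsilon)N},
\]
where $\beta(\epsilon)\to0$ as $\epsilon\to0$. The constant $c$ of Proposition \ref{dim} does not depend on $\epsilon$ or on the fibre. For small $\epsilon$ this is a contradiction.

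\smallskip\noindent
\emph{Step 2: unipotent invariance.}
We have $I_{ya^{-1}}=aI_ya^{-1}$, and this conjugation contracts $U$. We apply Poincar\'e recurrence three times. First, $I_y$ contains arbitrarily small non-trivial elements, so its Lie algebra $\fii_y$ is not zero. Second, $\fii_y$ is a recurrent point of $\Ad(a)$ in a Grassmannian. As $\Ad(a)$ is diagonalizable with positive eigenvalues, $\fii_y$ is fixed, and $y\mapsto\fii_y$ is $a$-invariant. Third, $\exp\fii_y$ scales $\mu_y^U$ by a character whose differential is contracted along the orbit of $a^{-1}$ or of $a$, so this character is trivial.

By (L4), $y\mapsto\fii_y$ is constant along $U$-orbits on a conull set. On the other hand $\fii_{yu}=\Ad(u)^{-1}\fii_y$ by (L1). So $\mu_y^U$ is carried by the normalizer of $\fii_y$ in $U$. This normalizer acts on $\exp\fii_y$ by automorphisms that preserve Haar measure, since $U$ is unipotent. Therefore the left-invariant measure $\mu_y^U$ is also right-invariant under $\exp\fii_y$.

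Now disintegrate $\mu$ over the Hecke-invariant map $y\mapsto\fii_y$. By \eqref{cond}, (L2) and (L3), almost every conditional measure is a Hecke measure invariant under $\exp(\RR Y')$, for some non-zero nilpotent $Y'\in\fg$. It suffices to show that such a probability measure $\mu'$ is the Haar measure.

\smallskip\noindent
\emph{Step 3: Ratner's theorem.}
By \cite{Rat}, each ergodic component of $\mu'$ under $\exp(\RR Y')$ is the invariant probability measure on a closed orbit $\Gamma Lg$. Here $L$ is a closed subgroup whose Lie algebra contains $\Ad(g)Y'$, and $\Gamma\cap L$ is a lattice in $L$. We may take for $g$ a typical point of the component, so that the conclusion of Corollary \ref{null} holds for $g$ and $Y'$.

The Zariski closure of $\Gamma\cap L$ in ${\rm Res}_{F/\QQ}\bG$ is defined over $\QQ$. By the Borel density theorem it contains the unipotent one-parameter subgroups of $L$. By Corollary \ref{null} it is therefore the whole group. So the Lie algebra of $L$ is an ideal of $\fg$ that contains a non-zero nilpotent element, and hence a non-compact simple factor. By strong approximation, $\Gamma L$ is dense in $G$. Thus almost every component is the Haar measure.\qed

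\subsection{Proof of Theorem \ref{thA}}
Pass to a subsequence along which $|\varphi_j|^2{\rm dvol}_M$ converges. The scalars $\chi_j(k)$ are bounded, so we may also assume that they converge for every $k$. The limit is a Hermitian character $\chi$ of $\sA$.

Regard $\varphi_j$ as a $\Lambda$-invariant function on $G/K\times V$. Each $\varphi_j(\cdot,x)$ is bounded in $L^2_{\rm loc}(G/K)$. With $\hbar=1/r_j$, hypothesis (i) says that it solves $(\hbar^2\Delta-1)\varphi=o(\hbar)$ in $L^2_{\rm loc}$. After a diagonal extraction, the limits
\[
\mu_{x,x'}(f)=\lim_j\sprod{{\rm Op}_\hbar(f)\varphi_j(\cdot,x)}{\varphi_j(\cdot,x')}
\]
exist for all $x,x'\in V$ and all $f\in C_c^\infty(T^*(G/K))$. By the standard theory of semiclassical measures \cite[Chapter 5]{Zw}, they form a positive semi-definite matrix of Radon measures on the unit cosphere bundle. The measure $\mu_{o,o}$ is invariant under the geodesic flow, and it projects to the limit of $|\varphi_j|^2{\rm dvol}$. The family is $\Lambda$-equivariant, and it satisfies (c) by hypothesis (ii).

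The $G$-orbits in the unit cosphere bundle are indexed by the unit vectors $Y$ in a closed Weyl chamber of $G$. The orbit of $Y$ is $G/K_Y$, where $K_Y$ is the centralizer of $Y$ in $K$. The geodesic flow acts on it by right translation by $\exp(tY)$. Disintegrate the family $(\mu_{x,x'})$ over the $\Lambda$-invariant function $Y$, and lift the conditional measures to $G$ as right $K_Y$-invariant measures. For almost every $Y$ we obtain a Hecke measure on $X$ that is invariant under $\exp Y$. By Theorem \ref{thB} it is a multiple of the Haar measure.

Integrating over $Y$ and projecting to $M$, we see that the limit of $|\varphi_j|^2{\rm dvol}_M$ is a multiple of ${\rm dvol}_M$. If $M$ is compact, this limit has total mass one. In rank one there is only one $Y$, so $\mu_{o,o}$ is a multiple of the Liouville measure.\qed

\begin{thebibliography}{99}

\bibitem{ART} J.-Ph.~Anker, B.~R\'emy and B.~Trojan, \emph{Construction of Brooks--Lindenstrauss kernels on affine buildings of arbitrary reduced type, with applications}, arXiv:2312.06860.

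\bibitem{BoT} A.~Borel and J.~Tits, \emph{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs. I}, Invent. Math. \textbf{12} (1971), 95--104.

\bibitem{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BL} Sh.~Brooks and E.~Lindenstrauss, \emph{Joint quasimodes, positive entropy, and quantum unique ergodicity}, Invent. Math. \textbf{198} (2014), 219--259.

\bibitem{BT} F.~Bruhat and J.~Tits, \emph{Groupes r\'eductifs sur un corps local. I}, Publ. Math. IH\'ES \textbf{41} (1972), 5--251.

\bibitem{Cas} W.~Casselman, \emph{The unramified principal series of $p$-adic groups. I. The spherical function}, Compositio Math. \textbf{40} (1980), 387--406.

\bibitem{Ciu} D.~Ciubotaru, \emph{Unitary representations attached to parabolic subgroups: the case of abelian unipotent radical}, arXiv:2510.11862.

\bibitem{DG} H.~Donnelly and N.~Garofalo, \emph{Riemannian manifolds whose Laplacians have purely continuous spectrum}, Math. Ann. \textbf{293} (1992), 143--161.

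\bibitem{EL} M.~Einsiedler and E.~Lindenstrauss, \emph{Diagonal actions on locally homogeneous spaces}, Clay Math. Proc. \textbf{10} (2010), 155--241.

\bibitem{dFS} A.~de Faveri and Z.~Shem-Tov, \emph{Mass equidistribution for lifts on hyperbolic $4$-manifolds}, arXiv:2603.01817.

\bibitem{HKP} T.~Haines, R.~Kottwitz and A.~Prasad, \emph{Iwahori--Hecke algebras}, J. Ramanujan Math. Soc. \textbf{25} (2010), 113--145.

\bibitem{Host} B.~Host, \emph{Nombres normaux, entropie, translations}, Israel J. Math. \textbf{91} (1995), 419--428.

\bibitem{JLLM} D.~Jiang, B.~Liu, C.-H.~Lo and L.~Mason-Brown, \emph{The FPP conjecture for $p$-adic groups}, arXiv:2509.18320.

\bibitem{Kato} S.~Kato, \emph{Irreducibility of principal series representations for Hecke algebras of affine type}, J. Fac. Sci. Univ. Tokyo \textbf{28} (1982), 929--943.

\bibitem{Lin} E.~Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. \textbf{163} (2006), 165--219.

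\bibitem{Luna} D.~Luna, \emph{Adh\'erences d'orbite et invariants}, Invent. Math. \textbf{29} (1975), 231--238.

\bibitem{Mac} I.~G.~Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras, 1971.

\bibitem{Rat} M.~Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. \textbf{134} (1991), 545--607.

\bibitem{RS} Z.~Rudnick and P.~Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. \textbf{161} (1994), 195--213.

\bibitem{Rud} D.~Rudolph, \emph{$\times2$ and $\times3$ invariant measures and entropy}, Ergodic Theory Dynam. Systems \textbf{10} (1990), 395--406.

\bibitem{Sak} Y.~Sakellaridis, \emph{Spherical functions on spherical varieties}, Amer. J. Math. \textbf{135} (2013), 1291--1381.

\bibitem{ST} Z.~Shem-Tov, \emph{Positive entropy using Hecke operators at a single place}, arXiv:2002.08057.

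\bibitem{SS1} Z.~Shem-Tov and L.~Silberman, \emph{Arithmetic quantum unique ergodicity for products of hyperbolic $2$- and $3$-spaces}, arXiv:2206.05955.

\bibitem{SS2} Z.~Shem-Tov and L.~Silberman, \emph{Homogeneity of arithmetic quantum limits for hyperbolic $4$-manifolds}, arXiv:2402.18218.

\bibitem{SV07} L.~Silberman and A.~Venkatesh, \emph{On quantum unique ergodicity for locally symmetric spaces}, Geom. Funct. Anal. \textbf{17} (2007), 960--998.

\bibitem{SV19} L.~Silberman and A.~Venkatesh, \emph{Entropy bounds and quantum unique ergodicity for Hecke eigenfunctions on division algebras}, arXiv:1606.02267.

\bibitem{Sound} K.~Soundararajan, \emph{Quantum unique ergodicity for ${\rm SL}_2(\mathbb Z)\backslash\mathbb H$}, Ann. of Math. \textbf{172} (2010), 1529--1538.

\bibitem{Zw} M.~Zworski, \emph{Semiclassical analysis}, Grad. Stud. Math. \textbf{138}, Amer. Math. Soc., 2012.

\end{thebibliography}

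\end{document}
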